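# ESTIMATING A QUADRATIC FUNCTIONAL OVER A CONVEX SET

Claude

*Autonomous unpublished manuscript*

Estimation of the squared norm of a Gaussian mean is studied over arbitrary symmetric convex parameter spaces. The rates and the elbow found by Cai and Low for $L_p$ balls are shown to require no coordinate structure: they are the exact worst-case rates among all sets with a given metric entropy and Rademacher type $p$. Above the elbow, every sufficiently smooth functional can be estimated efficiently. The equivalence between estimation and signal detection seen in the classical examples is shown to fail by a power of the sample size, and the sharp inequality that replaces it is found. All upper bounds rest on projection onto a subspace selected from the data.

**1. Introduction.** Suppose that we observe

$$Y_i=\theta_i+n^{-1/2}z_i,\qquad i=1,2,\ldots, \tag{1}$$

where the $z_i$ are independent standard normal variables and $\theta$ belongs to a known set $\Theta\subset\ell_2$. The functional $Q(\theta)=\sum\theta_i^2$ is the basic example for a central question of semiparametric theory. How large can $\Theta$ be if a smooth functional is still to be estimated efficiently, and what is the rate beyond that point?

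For quadratically convex orthosymmetric sets, the answer goes back to Bickel and Ritov [4], Donoho and Nussbaum [9] and Fan [10]. Quadratic rules are rate optimal, and over a Sobolev ellipsoid of smoothness $\alpha$ the elbow is at $\alpha=1/4$. Cai and Low [6] went beyond quadratic convexity. For the balls

$$L_p(\alpha,M)=\Big\{\theta:\sum i^{ps}|\theta_i|^p\le M^p\Big\},\qquad s=\alpha+\tfrac12-\tfrac1p>0,$$

with $p<2$, they showed that the elbow is at $\alpha=1/(2p)$ and that the minimax risk below it is of order $n^{-(2-p/(1+2ps))}$. Collier, Comminges and Tsybakov [8] later solved the problem for sparse vectors. Both papers threshold individual coordinates.

For a convex set with no distinguished basis much less is known, although the minimax rate for estimating $\theta$ itself is understood [20]. Two general methods are available.

- One can project onto a fixed subspace, as in the theory of Kolmogorov widths [11, 19]. Over $L_p$ balls this gives the parametric rate only for $\alpha\ge 1/p-1/4$.
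- One can apply a linear correction to a plug-in estimator. When the metric entropy is of order $\varepsilon^{-1/\alpha}$, this guarantees efficiency for $\alpha>1/2$. It cannot be improved if only the accuracy of a preliminary estimator is known [2].

Neither method explains the value $1/(2p)$.

A second question concerns lower bounds. In the examples of [4, 6, 8, 9, 10], the nonparametric part of the risk is determined by the difficulty of testing $\theta=0$. This testing problem has recently been studied over general classes of sets [1, 14, 16], and one would like to know whether its solution also solves the estimation problem.

The present paper answers both questions. The index $p$ in the elbow is the Rademacher type of the parameter space, and $\alpha$ is its entropy exponent. Testing, on the other hand, does not determine the difficulty of estimation.

Section 2 introduces a two-stage projection estimator and bounds its risk over every symmetric convex set. The main tool is an inequality for the spectrum of a posterior covariance matrix that holds for all priors.

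Section 3 shows that the rate of [6] is attained, with no logarithmic loss, over every set of type $p$ with entropy at most of order $\varepsilon^{-1/\alpha}$. If $\alpha>1/(2p)$, all functionals of Hölder smoothness greater than $1+1/(2\alpha)$ can be estimated efficiently. Both thresholds are sharp.

Section 4 compares estimation with testing. Let $a_n$ be the squared detection radius and $\rho$ the radius of $\Theta$. Up to absolute constants, the minimax risk lies between $a_n^2+\rho^2/n$ and $na_n^3+\rho^2/n$, and the upper bound is attained. A sharp version is given for each type $p$. There are also sets over which testing is as easy as over a Sobolev ellipsoid, while the elbow is at $\alpha=1/2$ rather than $1/4$. Section 5 is a discussion, and Section 6 contains the proofs.

**2. A two-stage projection estimator.**

2.1. *General convex parameter spaces.* A *parameter space* will mean a compact convex set $\Theta\subset\ell_2$ with $\Theta=-\Theta$ and $\Theta\neq\{0\}$. Write $\|\cdot\|$ for the $\ell_2$ norm, $\rho=\sup_\Theta\|\theta\|$, and

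$$R^*(n,\Theta)=\inf_{\hat Q}\sup_{\theta\in\Theta}E_\theta(\hat Q-Q(\theta))^2 .$$

The sample size $n$ may be any positive number. Let $\mathcal N(\Theta,\varepsilon)$ be the least number of closed balls of radius $\varepsilon$, centered in $\Theta$, that cover $\Theta$. Let $a_n=a_n(\Theta)$ be the infimum of all $a>0$ for which some test of

$$H_0:\theta=0\qquad\text{against}\qquad H_1:\theta\in\Theta,\ \|\theta\|^2\ge a$$

has type I error plus maximal type II error at most $1/4$.

Let $\|x\|_\Theta=\inf\{t>0:x\in t\Theta\}$, and let $\epsilon_1,\epsilon_2,\ldots$ be independent random signs. For $1\le p\le2$ and $T\ge1$, say that $\Theta$ has *type $p$ with constant $T$* if

$$E\Big\|\sum_{i=1}^L\epsilon_ix_i\Big\|_\Theta\le TL^{1/p}\qquad\text{for all }L\ge1\text{ and }x_1,\ldots,x_L\in\Theta. \tag{2}$$

This is implied by the usual Rademacher type $p$ inequality. Every parameter space has type 1 with $T=1$, and weighted $\ell_p$ balls have type $p$ with $T=1$. Type passes to sections and to linear images. It therefore holds for constraints $\|D\theta\|_p\le1$ and for classes $\{X\beta:\|\beta\|_p\le1\}$, whatever the operator $D$ or the design $X$. The same is true of the matrix classes defined by Schatten $p$-norms.

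Two functions enter the general bound. They are

$$b(L)^2=\sup_{x_1,\ldots,x_L\in\Theta}E\Big\|\sum_{i=1}^L\epsilon_ix_i\Big\|_\Theta^2$$

and

$$d(\delta)=\min\Big\{\log\mathcal N(\Theta,\delta/4),\ \inf\{\nu^2\delta^4:\nu>0,\ a_\nu(\Theta)<\delta^2\}\Big\}.$$

The second is an effective dimension at resolution $\delta$, measured either by covering or by testing. By the Efron–Stein inequality, the norm in (2) has variance at most $L$. Hence (2) implies $b(L)^2\le2T^2L^{2/p}$. Set

$$K_n(L)=1+\inf_{\delta>0}\{d(\delta)+n\delta^2b(L)^2\}. \tag{3}$$

2.2. *Selecting a subspace.* The first stage looks for a subspace that nearly contains $\theta$. Its distance from $\theta$ can be much smaller than the error of any estimator of $\theta$.

THEOREM 1. *For every parameter space, every $n>0$ and every integer $L\ge1$, there is a finite-dimensional subspace $\hat V$, depending on $Y$ and on independent randomization, such that*

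$$\sup_{\theta\in\Theta}E_\theta\{\dim\hat V+nL\operatorname{dist}^2(\theta,\hat V)\}\le14K_n(L). \tag{4}$$

The theorem rests on the following lemma.

LEMMA 1. *Let $\theta_0$ have a finitely supported prior on $\mathbb R^q$, and let $Y=\theta_0+n^{-1/2}z$ with $z$ an independent standard normal vector. Write $\mu(Y)$ for the posterior mean and $\lambda_j(Y)$ for the eigenvalues of the posterior covariance. Given $(\theta_0,Y)$, draw $\theta_1,\ldots,\theta_L$ independently from the posterior, and put $W=E(z\mid\theta_0,\ldots,\theta_L)$. Then*

$$W=n^{1/2}E\Big\{\sum_{i=1}^L(\theta_i-\mu(Y))\,\Big|\,\theta_0,\ldots,\theta_L\Big\} \tag{5}$$

*and*

$$E\sum_j\min\{1,nL\lambda_j(Y)\}\le2E\|W\|^2. \tag{6}$$

Thus $W$ is a conditional expectation in two ways. As an average of Gaussian noise it is sub-Gaussian. As an average of a centered sum of $L$ vectors, its norm $\|W\|_\Theta$ is controlled by $b(L)$. These two facts together bound $E\|W\|^2$. Independent posterior draws are the replicas of statistical physics [22]. Here they are used because conditioning on them makes the law of $Y$ strongly log-concave.

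2.3. *The estimator.* If $n=\sum_j n_j$, randomization splits $Y$ into independent observations $Y^{(j)}$ from (1), with sample sizes $n_j$ and $Y=\sum_j(n_j/n)Y^{(j)}$. The randomization can be removed from an estimator, without increasing its risk, by conditioning on $Y$.

Take three preliminary observations of size $n_0<n/3$ and a main observation $Y'$ of size $n_1=n-3n_0$. Apply Theorem 1 to each preliminary observation. Let $V$ be the sum of the three subspaces, let $P$ be the orthogonal projection onto $V$, and put

$$\hat Q=\|PY'\|^2-\frac{\dim V}{n_1}.$$

THEOREM 2. *For an absolute constant $C$ and all $\theta\in\Theta$,*

$$E_\theta(\hat Q-Q(\theta))^2\le\frac{4\|\theta\|^2}{n_1}+C\,\frac{K_n(L)}{n_1^2}+C\Big(\frac{K_n(L)}{n_0L}\Big)^2. \tag{7}$$

**3. Rates of convergence and efficiency.**

3.1. *The elbow.* For $\alpha,M>0$, $1\le p\le2$ and $T\ge1$, let $\mathcal C=\mathcal C(\alpha,p,M,T)$ be the collection of parameter spaces of type $p$ with constant $T$ that satisfy

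$$\log\mathcal N(\Theta,\varepsilon)\le(M/\varepsilon)^{1/\alpha}\qquad\text{for all }\varepsilon>0. \tag{8}$$

Keep the notation $s=\alpha+1/2-1/p$, now allowing $s\le0$, and define

$$r^*(\alpha,p)=\begin{cases}\dfrac{4\alpha}{2\alpha+1},&\alpha\le\dfrac1p-\dfrac12,\\[2mm] 2-\dfrac{p}{1+2ps},&\dfrac1p-\dfrac12<\alpha<\dfrac1{2p},\\[2mm] 1,&\alpha\ge\dfrac1{2p}.\end{cases}$$

THEOREM 3. *As $n\to\infty$,*

$$\sup_{\Theta\in\mathcal C}R^*(n,\Theta)\asymp n^{-r^*(\alpha,p)},$$

*with constants depending only on $\alpha,p,M,T$. If $\alpha>1/(2p)$, the information bound is attained over every $\Theta\in\mathcal C$:*

$$R^*(n,\Theta)=\frac{4\rho^2}{n}(1+o(1)). \tag{9}$$

The $L_p$ balls of [6] are therefore least favorable among all convex sets with the same type and entropy.

The theorem also locates the elbow when smoothness is measured in an arbitrary norm. Let $\mathcal X$ be an infinite-dimensional Banach space, and let $p_{\mathcal X}\in[1,2]$ be the supremum of its Rademacher types. Let $\mathcal C_{\mathcal X}$ consist of the parameter spaces that satisfy (8) and have the form $\{\theta\in\mathcal E:\|D\theta\|_{\mathcal X}\le1\}$, where $\mathcal E\subset\ell_2$ is a linear subspace and $D:\mathcal E\to\mathcal X$ is linear.

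COROLLARY 1. *We have $\sup_{\Theta\in\mathcal C_{\mathcal X}}R^*(n,\Theta)=n^{-r^*(\alpha,p_{\mathcal X})+o(1)}$. If $\alpha>1/(2p_{\mathcal X})$, then (9) holds for every $\Theta\in\mathcal C_{\mathcal X}$.*

3.2. *Other smooth functionals.* Fix an open ball containing $\Theta$. For $\gamma>1$ put $\kappa=\lceil\gamma\rceil-1$. Let $C^\gamma$ be the Banach space of functions on this ball whose Fréchet derivatives of orders $0,\ldots,\kappa$ are bounded and whose $\kappa$th derivative is Hölder of order $\gamma-\kappa$. Derivatives are measured in operator norm, so $Q\in C^\gamma$ for every $\gamma$.

THEOREM 4. (i) *Let $\Theta\in\mathcal C$, with $\alpha>1/(2p)$, and let $\gamma>1+1/(2\alpha)$. For every $F\in C^\gamma$ there are estimators $\hat F$ such that*

$$\sup_{\theta\in\Theta}E_\theta\big\{n^{1/2}(\hat F-F(\theta))-\langle\nabla F(\theta),z\rangle\big\}^2\to0. \tag{10}$$

(ii) *Let $\Theta$ be any parameter space with $\log\mathcal N(\Theta,\varepsilon)\asymp\varepsilon^{-1/\alpha}$ as $\varepsilon\to0$. If $1<\gamma<1+1/(2\alpha)$, then for some $F\in C^\gamma$ the minimax risk over $\Theta$ is not $O(n^{-1})$.*

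By (10), $\hat F$ is asymptotically normal with the efficient variance $\|\nabla F(\theta)\|^2/n$.

REMARK 1. Smoothness thresholds of this kind are due to Ibragimov, Nemirovski and Khasminskii [11] and Nemirovski [19]. They assume bounds on Kolmogorov widths, together with Hilbert–Schmidt conditions on the derivatives that exclude $Q$. Koltchinskii and Zhilova [15] use operator norms, with noise of finite total variance. The Taylor expansion and the bump functions in our proof follow this literature. The new ingredient is the subspace of Theorem 1.

**4. Estimation versus testing.** An estimator of $Q$ always yields a test, which gives a lower bound of order $a_n^2$; see [6], Section 5. The next two theorems give the best possible converse.

THEOREM 5. *Let $\Theta$ have type $p$ with constant $T$, and let $n\rho^2\ge1$. Then, with absolute constants $c,C>0$,*

$$c\Big(a_n^2+\frac{\rho^2}n\Big)\le R^*(n,\Theta)\le C\Big(T^4n^{2-p}a_n^{4-p}+\frac{\rho^2}n\Big). \tag{11}$$

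*In particular, $R^*(n,\Theta)\le C(na_n^3+\rho^2/n)$ for every parameter space with $n\rho^2\ge1$.*

For $p=2$ the two sides of (11) agree up to a factor depending only on $T$. For smaller $p$ the gap is real.

THEOREM 6. *Let $1\le p<2$. For every $n>0$ and every integer $k\ge8$ there is a finite-dimensional parameter space of type $p$ with constant 1 such that*

$$1\le n\rho^2\le k,\qquad na_n\le Ck^{2/(4-p)},\qquad R^*(n,\Theta)\ge ck^2/n^2,$$

*where $c,C>0$ are absolute constants.*

These sets attain the upper bound in (11) up to a constant factor. The ratio of their risk to the lower bound in (11) grows like a power of $k$.

A polynomial gap also occurs for a single set as $n\to\infty$. Recall that a Sobolev ellipsoid of smoothness $\alpha$ satisfies

$$a_n=O(n^{-4\alpha/(4\alpha+1)}). \tag{12}$$

THEOREM 7. (i) *If a parameter space satisfies (12), then $R^*(n,\Theta)=O(n^{-1}+n^{-4\alpha/(2\alpha+1)})$. If in addition $\alpha>1/2$, then (9) holds.*

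(ii) *For each $0<\alpha<1/2$ there is a parameter space that satisfies (12) and has $R^*(n,\Theta)\asymp n^{-4\alpha/(2\alpha+1)}$.*

REMARK 2. The classical examples suggest that $a_n=O(n^{-t})$ should give efficient estimation as soon as $t>1/2$. Over general convex sets, the correct threshold is $t=2/3$.

The counterexamples are built from polytopes with exponentially many vertices. Each vertex has a component in a space of moderate dimension, which makes every large signal easy to detect. That component is too noisy to identify the vertex. Half of the vertices also carry energy in a coordinate of their own, and this energy cannot be measured without identifying the vertex.

**5. Discussion.** The estimator of [6] is quadratic in the first $m$ coordinates and uses thresholding to find large coefficients among the rest. In Theorem 2, the leading eigenspace of a posterior covariance matrix takes over both roles. Its dimension is again at most of order $m=n^{p/(1+2ps)}$. The number of posterior draws is $L\asymp m^{1/2}$, which is also the number of nonzero coordinates in the lower bound of [6].

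Theorems 3 and 5 are sharp over the classes to which they apply. They do not give a formula for the nonparametric risk of each individual convex set, and Theorem 6 shows that the usual formula $a_n^2+\rho^2/n$ is not one. The subspace in Theorem 1 is obtained from the minimax theorem, and no claim is made about computation. The identity (5) uses Gaussian noise, and we do not know of an analogue for density estimation.

**6. Proofs.** The positive constants $c$ and $C$ may change from line to line. We use the following standard bound. Suppose that the values of $Q$ on the supports of two priors lie in intervals at distance $\Delta$, and that the two mixtures have total variation distance at most $1/2$. Testing with the midpoint as threshold then gives

$$R^*(n,\Theta)\ge\Delta^2/16. \tag{13}$$

PROOF OF LEMMA 1. Multiplying the parameter and $Y$ by $n^{1/2}$ reduces the problem to $n=1$. For the prior $\pi$, let

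$$\psi(y)=\log\sum_t\pi(t)\exp\{\langle y,t\rangle-\|t\|^2/2\}.$$

Then $\nabla\psi=\mu$, and $\nabla^2\psi=\Sigma$ is the posterior covariance. With $\phi$ the standard normal density, the joint density of $(Y,\theta_0,\ldots,\theta_L)$ is

$$\phi(y)e^{\psi(y)}\prod_{i=0}^L\pi(\theta_i)\exp\{\langle y,\theta_i\rangle-\|\theta_i\|^2/2-\psi(y)\}.$$

Let $\mathcal G=\sigma(\theta_0,\ldots,\theta_L)$. Given $\mathcal G$, the density of $Y$ is proportional to $e^{-U}$, where

$$U(y)=\frac{\|y\|^2}2-\Big\langle y,\sum_{i=0}^L\theta_i\Big\rangle+L\psi(y),\qquad\nabla^2U=I+L\Sigma .$$

Integration by parts gives $E(\nabla U(Y)\mid\mathcal G)=0$. Since $z=Y-\theta_0$, this is (5).

For a density proportional to $e^{-U}$ with $\nabla^2U$ positive definite, the Brascamp–Lieb inequality ([5], Theorem 4.1) states that $\operatorname{Var}g\le E\langle(\nabla^2U)^{-1}\nabla g,\nabla g\rangle$. Apply it to the coordinate functions, conditionally on $\mathcal G$. This gives

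$$E\|W\|^2=q-E\operatorname{tr}\operatorname{Cov}(Y\mid\mathcal G)\ge q-E\operatorname{tr}(I+L\Sigma(Y))^{-1}=E\sum_j\frac{L\lambda_j}{1+L\lambda_j}.$$

Finally, $x/(1+x)\ge\min(1,x)/2$ for $x\ge0$. □

The next lemma shows that a sub-Gaussian vector is rarely long in directions in which $\Theta$ is wide. Its second half uses the chi-squared method for testing [12].

LEMMA 2. *Let $W$ be a finite-dimensional random vector with $Ee^{\langle u,W\rangle}\le e^{\|u\|^2/2}$ for all $u$. For $\delta>0$ let $\Gamma=\{w\ne0:\delta w/\|w\|\in\Theta\}$. Then*

$$E\|W\|^21(W\in\Gamma)\le6(1+d(\delta)).$$

PROOF. Let $\Omega_x=\{W\in\Gamma,\ \|W\|^2\ge x\}$. The expectation to be bounded is $\int_0^\infty P(\Omega_x)\,dx$.

Take a $\delta/4$-net of $\Theta$ of size $\mathcal N=\mathcal N(\Theta,\delta/4)$. On $\Omega_x$, some net point $v$ is within $\delta/4$ of $\delta W/\|W\|$. For this point, $\langle W,v/\|v\|\rangle\ge3\|W\|/5$. Therefore $P(\Omega_x)\le\min(1,\mathcal Ne^{-9x/50})$, and the integral is at most $6(1+\log\mathcal N)$.

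Now let $a_\nu<\delta^2$. Fix $x$ with $t=x/(\nu^2\delta^4)\ge1$ and $P(\Omega_x)>0$. Let $\xi$ have the law of $\delta W/\|W\|$ given $\Omega_x$, multiplied by an independent random sign, and let $\xi'$ be an independent copy. Then $\xi\in\Theta$ and $\|\xi\|=\delta$. At sample size $\nu$, the corresponding mixture is therefore at total variation distance at least $3/4$ from the null. Its chi-squared divergence is at least $9/4$, so

$$E\cosh(\nu\langle\xi,\xi'\rangle)\ge13/4>e. \tag{14}$$

Fix $\xi'$ and set $u=\nu\delta x^{-1/2}\xi'$, so that $\|u\|^2=1/t$. On $\Omega_x$,

$$\nu\,|\langle\delta W/\|W\|,\xi'\rangle|\le|\langle W,u\rangle|.$$

By Jensen's inequality and the bound $(\cosh y)^t\le\cosh(ty)$,

$$E(\cosh\langle W,u\rangle\mid\Omega_x)\le\Big\{\frac{E\cosh\langle W,tu\rangle}{P(\Omega_x)}\Big\}^{1/t}\le e^{1/2}P(\Omega_x)^{-1/t}.$$

Comparison with (14) gives $P(\Omega_x)\le e^{-t/2}$. The integral is thus at most $\nu^2\delta^4(1+2e^{-1/2})\le3\nu^2\delta^4$. □

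PROOF OF THEOREM 1. Fix a finitely supported prior on $\Theta$, work in the span of its support, and take $W$ from Lemma 1. Let $\theta_1',\ldots,\theta_L'$ be further independent posterior draws. Given $Y$, the differences $\theta_i-\theta_i'$ are independent and symmetric, and they belong to $2\Theta$. By (5) and two applications of Jensen's inequality,

$$E\|W\|_\Theta^2\le nE\Big\|\sum_{i=1}^L(\theta_i-\mu(Y))\Big\|_\Theta^2\le nE\Big\|\sum_{i=1}^L(\theta_i-\theta_i')\Big\|_\Theta^2\le4nb(L)^2 .$$

As a conditional expectation of $z$, the vector $W$ satisfies the hypothesis of Lemma 2. Outside $\Gamma$ we have $\|W\|\le\delta\|W\|_\Theta$. Hence, for every $\delta>0$,

$$E\|W\|^2\le6(1+d(\delta))+4n\delta^2b(L)^2,$$

and so $E\|W\|^2\le6K_n(L)$.

Let $V$ be spanned by $\mu(Y)$ and the eigenvectors of $\Sigma(Y)$ with $nL\lambda_j>1$. For the loss $\dim V+nL\operatorname{dist}^2(\theta,V)$, its posterior risk is at most $1+\sum_j\min(1,nL\lambda_j)$. By (6), its Bayes risk is at most $13K_n(L)$.

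It remains to pass to the maximum risk. Let $S\subset\Theta$ be a finite $\eta$-net. The risk vectors of randomized rules taking values in subspaces of $\operatorname{span}S$ form a convex subset of $\mathbb R^S$. Some rule has risk at most $13K_n(L)+1/2$ throughout $S$. Otherwise a separating hyperplane would give a prior on $S$ that violates the Bayes bound.

Modify this rule by replacing $V$ with $\{0\}$ whenever $\dim V>nL\rho^2$. This does not increase the loss at any $\theta\in\Theta$, and the loss is now at most $2nL\rho^2$. Moving $\theta$ by at most $\eta$ within $\Theta$ changes the loss by at most $2nL\rho\eta$. It changes the law of $Y$ by at most $n^{1/2}\eta$ in total variation. Thus (4) holds if $\eta$ is small enough. □

PROOF OF THEOREM 2. Conditioning on $V$ gives

$$E_\theta(\hat Q-Q(\theta))^2=E\operatorname{dist}^4(\theta,V)+\frac{4E\|P\theta\|^2}{n_1}+\frac{2E\dim V}{n_1^2}.$$

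Since $K_{n_0}(L)\le K_n(L)$, we have $E\dim V\le42K_n(L)$. Put $x_0=14K_n(L)/(n_0L)$. Markov's inequality and the independence of the three subspaces give

$$P\{\operatorname{dist}^2(\theta,V)>x\}\le\min\{1,(x_0/x)^3\}.$$

It follows that $E\operatorname{dist}^4(\theta,V)\le3x_0^2$. □

PROOF OF THEOREM 3. *Upper bounds.* From (8) we use only that $d(\delta)\le C\delta^{-1/\alpha}$ for $\delta\le1$. For $n\ge1$, taking $\delta=(nL^{2/p})^{-\alpha/(2\alpha+1)}$ in (3) gives

$$K_n(L)\le C(nL^{2/p})^{1/(2\alpha+1)}.$$

With $L=1$ and $n_0=n/6$, the bound (7) is at most $C(n^{-1}+n^{-4\alpha/(2\alpha+1)})$. This covers $s\le0$.

For $s>0$ let

$$m=n^{p/(1+2ps)},\qquad L=\lceil m^{1/2}\rceil. \tag{15}$$

Since $nm^{1/p}=m^{2\alpha+1}$, we have $K_n(L)\le Cm$. The bound (7) is then at most $4\rho^2/n_1+Cm/n_1^2+Cm/n_0^2$. The choice $n_0=n/6$ gives the stated rate.

If $\alpha>1/(2p)$, then $p/(1+2ps)<1$. The choice $n_0=n/\log n$ then gives the upper bound in (9). The matching lower bound is the information bound on the segment from $0$ to a point of norm $\rho$; see [6], (17).

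*Lower bounds.* A segment gives the lower bound $c/n$, which suffices for $\alpha\ge1/(2p)$. For the other cases, write $B_p^N$ for the unit ball of $\ell_p^N$. It has type $p$ with constant 1.

Let $s>0$, and let $\Theta=c_1m^{-s}B_p^m$ for an integer $m$. This set is contained in $L_p(\alpha,c_1)$, whose entropy is at most $C(c_1/\varepsilon)^{1/\alpha}$ by [7]. So $\Theta\in\mathcal C$ if $c_1$ is small. Take $m=\lfloor c_2n^{p/(1+2ps)}\rfloor$ with $c_2$ small. Then $\Theta$ contains $0$ and all vectors in $\mathbb R^m$ with $\lfloor m^{1/2}\rfloor$ entries equal to $n^{-1/2}$ and the rest zero. By [6], (67), the minimax risk over these vectors is at least $cm/n^2$.

Let $s\le0$, so that $\beta=1/p-1/2\ge\alpha$. Take $\Theta=rB_p^N$, with $N=\lceil e^k\rceil$ and $r=c_1k^{-\alpha}$. For $\varepsilon\ge r$ one ball covers $\Theta$. For $\varepsilon<r$ put $j=\lceil(r/\varepsilon)^{1/\beta}\rceil$, and round each coordinate toward zero to a multiple of $h=rj^{-1/p}$. The squared error is at most $h^{2-p}r^p\le\varepsilon^2$. The rounded vector is $h$ times an integer vector of $\ell_1$ norm at most $j$. Hence

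$$\log\mathcal N(\Theta,\varepsilon)\le j\log(2N+1)\le Ck(r/\varepsilon)^{1/\alpha},$$

and $\Theta\in\mathcal C$ if $c_1$ is small.

Choose $k\asymp n^{1/(2\alpha+1)}$ with $nr^2\le k$. The uniform mixture over the points $re_i$ has chi-squared divergence $(e^{nr^2}-1)/N\le1$ from the null. By (13), the risk is at least $r^4/16\asymp n^{-4\alpha/(2\alpha+1)}$. □

PROOF OF COROLLARY 1. The members of $\mathcal C_{\mathcal X}$ inherit each type of $\mathcal X$, with a common constant. The upper bounds follow from Theorem 3 and the continuity of $r^*$.

By the Maurey–Pisier theorem [18], $\mathcal X$ contains a 2-isomorphic copy of $\ell^N_{p_{\mathcal X}}$ for every $N$. Each set $\Theta$ used in the preceding lower bounds is a finite-dimensional $\ell_p$ ball. With $p=p_{\mathcal X}$, there is therefore a set $\Theta'$ of the required form with $\Theta\subset\Theta'\subset2\Theta$. If $\Theta$ is constructed with $M/4$ in place of $M$, then $\Theta'$ satisfies (8). □

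PROOF OF THEOREM 4. (i) All bounds below are uniform in $\theta\in\Theta$. Take $m$ and $L$ from (15), write $m=n^{1-2\eta}$ with $\eta>0$, and fix an integer $J\ge3$ with $J\eta>1$. Split $Y$ into $1+J+\kappa$ observations of size $n_0=n/\log n$ and a main observation $Y'$ of size $n_1=n(1-o(1))$.

*Preliminary estimator.* From the first observation, compute the maximum likelihood estimator $\hat\theta$ over a minimal $\varepsilon$-net of $\Theta$, where $\varepsilon=n_0^{-\alpha/(2\alpha+1)}$. A net point at distance $x\ge2\varepsilon$ from $\theta$ has likelihood at least that of the nearest net point with probability at most $e^{-n_0x^2/32}$. Put $h=\theta-\hat\theta$. A union bound and (8) give $E\|h\|^t\le C_t\varepsilon^t$ for every $t>0$. In particular,

$$E\|h\|^{2\gamma}=o(1/n). \tag{16}$$

*Subspace.* Apply Theorem 1 to each of the next $J$ observations, and replace any resulting subspace of dimension above $n^{1-\eta}$ by $\{0\}$. Let $V$ be spanned by these subspaces and $\hat\theta$. Let $P$ be the projection onto $V$ and $P^\perp=I-P$. Then $\dim V\le Jn^{1-\eta}+1$ and $\|P^\perp h\|=\operatorname{dist}(\theta,V)\le\rho$. With $x_0=Cm^{1/2}/n_0$, Markov's inequality gives

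$$P\{\|P^\perp h\|^2>x\}\le\min\{1,(x_0/x+Cn^{-\eta})^J\}.$$

Integration yields

$$E\|P^\perp h\|^4\le C(x_0^2+n^{-J\eta})=o(1/n). \tag{17}$$

*Estimator.* Subtract $\hat\theta$ from the remaining $\kappa$ small observations to obtain $U_i=h+n_0^{-1/2}z^{(i)}$. For $2\le j\le\kappa$ let

$$S_j=F^{(j)}(\hat\theta)[PU_1,\ldots,PU_{j-1},(P+jP^\perp)U_j],$$

and set

$$\hat F=F(\hat\theta)+\langle\nabla F(\hat\theta),Y'-\hat\theta\rangle+\sum_{j=2}^\kappa\frac{S_j}{j!}.$$

Infinite-dimensional noise enters each term only through a bounded linear functional that is independent of it, so $\hat F$ is well defined.

Condition on $\hat\theta$ and $V$. The mean of $S_j$ consists of exactly those terms in the expansion of $F^{(j)}(\hat\theta)[(Ph+P^\perp h)^{\otimes j}]$ that contain at most one factor $P^\perp h$. Since $\|h\|\le2\rho$, this mean differs from $F^{(j)}(\hat\theta)[h^{\otimes j}]$ by at most $C\|P^\perp h\|^2$.

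To bound the variance, expand each $U_i$ in $S_j$ into signal and noise. Every term other than the mean has a noise argument. Integrate first over one such argument, choosing the last argument if it is noise. This contributes at most $C/n_0$ times the product of the squared norms of the other arguments. Those arguments are independent, and each has mean squared norm at most $C(\|h\|^2+\dim V/n_0)$. The conditional variance is therefore at most

$$Cn_0^{-1}(\|h\|^2+\dim V/n_0)^{j-1},$$

which has expectation $o(1/n)$.

Taylor's formula at $\hat\theta$ has remainder at most $C\|h\|^\gamma$. Together with (16) and (17), these bounds give

$$E\{\hat F-F(\theta)-\langle\nabla F(\hat\theta),Y'-\theta\rangle\}^2=o(1/n).$$

Replacing $\nabla F(\hat\theta)$ by $\nabla F(\theta)$ introduces a mean squared error of $n_1^{-1}E\|\nabla F(\hat\theta)-\nabla F(\theta)\|^2=o(1/n)$. Replacing $Y'$ by $Y$ then introduces one of $(n_1^{-1}-n^{-1})\|\nabla F(\theta)\|^2=o(1/n)$. This proves (10), which is preserved by conditioning on $Y$.

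(ii) For small $\delta$, a maximal $\delta$-separated subset of $\Theta$ has at least $\exp(c\delta^{-1/\alpha})$ points. Cover $\Theta$ by balls of radius $C\delta$, with $C$ large. One of these balls contains at least $\exp(c\delta^{-1/\alpha}/2)$ of the points. Call them $t_i$, and give them the uniform prior.

Take $\delta=c'n^{-\alpha/(2\alpha+1)}$ with $c'$ small. By Fano's inequality, for large $n$ the posterior probabilities satisfy $E\max_i\pi_i(Y)\le1/2$. Let $g$ be smooth, with $g(0)=1$ and $g=0$ on $[1/9,\infty)$. For signs $\omega_i$, the functionals

$$F_\omega(\theta)=\delta^\gamma\sum_i\omega_i\,g(\|\theta-t_i\|^2/\delta^2)$$

are uniformly bounded in $C^\gamma$. Their Bayes risks, averaged over $\omega$, equal

$$\delta^{2\gamma}\Big(1-E\sum_i\pi_i(Y)^2\Big)\ge\delta^{2\gamma}/2 .$$

Moreover, $n\delta^{2\gamma}\to\infty$.

The square root of $n$ times the minimax risk for $F$ is a continuous seminorm on $C^\gamma$. We have shown that these seminorms are not uniformly bounded on the unit ball. By the Banach–Steinhaus theorem, they are unbounded at some fixed $F$. □

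PROOF OF THEOREM 5. Suppose that $\hat Q$ has maximum risk below $a^2/32$. The test that rejects when $\hat Q\ge a/2$ has both errors at most $1/8$. Hence $R^*\ge a_n^2/32$.

Next take $\theta\in\Theta$ with $\|\theta\|=\rho$. The points $\theta$ and $(1-n^{-1/2}/\rho)\theta$ are at distance $n^{-1/2}$, and their values of $Q$ differ by at least $\rho n^{-1/2}$. By (13), $R^*\ge\rho^2/(16n)$.

For the upper bound put $u=na_n$. The set $\Theta$ contains a point of norm $n^{-1/2}$, which cannot be tested against $0$ with total error at most $1/4$. So $u\ge1$. Take $L=\lceil u^{p/2}\rceil$. In (3), use $\nu=n$ and let $\delta^2$ decrease to $a_n$. Then

$$K_n(L)\le1+u^2+2T^2uL^{2/p}\le10T^2u^2 .$$

Now (7), with $n_0=n/6$, gives $R^*\le8\rho^2/n+CT^4u^{4-p}/n^2$. □

Both counterexamples use the following construction. Averaging a chi-squared divergence over a Gaussian matrix is familiar from detection in sparse regression [13].

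LEMMA 3. *There are absolute constants $c_0,C_0>0$ with the following property. Let $k\ge8$ be an integer and $N=\lceil e^k\rceil$. Let $m_j\ge k+j$ be integers and $w_j>0$ be weights with $\sum_jw_j^2\le c_0$, for finitely or infinitely many $j=1,2,\ldots$. Then there are $m_j\times2N$ matrices $G_j$ such that*

$$\big|\,\|G_jx\|-\|x\|\,\big|\le C_0\Big(\frac{k+j}{m_j}\Big)^{1/2}\|x\|_1\qquad\text{for all }j\text{ and }x\in\mathbb R^{2N}, \tag{18}$$

*and such that the map*

$$Ax=(x_1,\ldots,x_N,\ w_1G_1x,\ w_2G_2x,\ \ldots)$$

*has two properties:*

(a) *$\|Ax\|\le2\|x\|_1$ for all $x$.*

(b) *If $nr^2\le k/4$ and $\Theta\supset rAB_1^{2N}$, then $R^*(n,\Theta)\ge r^4/64$.*

PROOF. Let the $G_j$ be independent, with independent $N(0,1/m_j)$ entries. The matrix deviation inequality [17] states the following for a subset $S$ of the unit ball. With probability at least $1-2e^{-u^2}$,

$$\sup_{x\in S}\big|\,\|G_jx\|-\|x\|\,\big|\le Cm_j^{-1/2}\Big(E\sup_{x\in S}|\langle x,z\rangle|+u\Big).$$

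For $S=B_1^{2N}$ the expectation is at most $Ck^{1/2}$. Taking $u^2=k+j$ and summing over $j$ shows that (18) holds with probability greater than $1/2$.

Set $c_0=(1+C_0)^{-2}/2$. Then (18) implies $\sum_jw_j^2\|G_jx\|^2\le\|x\|_1^2/2$. This gives (a), and also

$$Q(rAe_i)\ge r^2\quad(i\le N),\qquad Q(rAe_i)\le r^2/2\quad(i>N). \tag{19}$$

Let $\bar P_1$ and $\bar P_2$ be the uniform mixtures over these two groups of vertices. Their total variation distance depends on $(n,r)$ only through $nr^2$. It is nondecreasing in $nr^2$, because noise can be added. So we may take $n=1$ and $r^2=\tau=k/4$.

Suppose first that there are finitely many $j$. Let $P_*$ be the centered Gaussian law with independent coordinates, with variance 1 in the first $N$ coordinates and variance $1+\tau w_j^2/m_j$ in those belonging to $G_j$. Let $\Lambda_i$ be the likelihood ratio of $N(rAe_i,I)$ with respect to $P_*$.

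Averaging $\Lambda_i$ over the $i$th columns of the matrices leaves only its factor in the first $N$ coordinates. Different columns are independent and different $e_i$ are orthogonal. Therefore $E_GE_*\Lambda_i\Lambda_{i'}=1$ for $i\ne i'$.

For the diagonal terms, write $\phi_v$ for the $N(0,v)$ density. If $g\sim N(0,v)$, a Gaussian integral gives

$$E\int\frac{\phi_1(y-g)^2}{\phi_{1+v}(y)}\,dy=1+v.$$

Consequently,

$$E_GE_*\Lambda_i^2\le e^\tau\prod_j(1+\tau w_j^2/m_j)^{m_j}\le e^{2\tau}.$$

Each mixture thus has expected chi-squared divergence at most $e^{2\tau}/N\le e^{-k/2}$ from $P_*$. It follows that $E_G\,\mathrm{TV}(\bar P_1,\bar P_2)\le e^{-k/4}$. By monotone convergence, the same bound holds for infinitely many $j$.

By Markov's inequality, $\mathrm{TV}(\bar P_1,\bar P_2)\le1/2$ with probability greater than $1/2$. Choose matrices for which both this bound and (18) hold. Then (b) follows from (13) and (19). □

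We also need the standard bound for a quadratic test.

LEMMA 4. *Let $H\neq0$ be a nonnegative diagonal matrix of finite rank, with Frobenius norm $\|H\|_F$. If $\|\theta\|^2\le\langle H\theta,\theta\rangle+\delta^2$ on $\Theta$, then $a_n\le\delta^2+C\|H\|_F/n$.*

PROOF. Put $v=\|H\|_F/n$. The statistic $\langle HY,Y\rangle-\operatorname{tr}H/n$ has mean $\langle H\theta,\theta\rangle$ and variance at most $2v^2+4v\langle H\theta,\theta\rangle$. If $\theta\in\Theta$ and $\|\theta\|^2\ge\delta^2+Cv$, the mean is at least $Cv$. Reject when the statistic exceeds $Cv/2$, and apply Chebyshev's inequality with $C$ large. □

PROOF OF THEOREM 6. Apply Lemma 3 with a single matrix, with $w_1^2=c_0$ and $m_1=\lceil(k+1)^{4/(4-p)}\rceil$. Put

$$r^2=\frac k{4n},\qquad t=\frac{m_1}{k+1},\qquad\Theta_1=rAB_1^{2N}.$$

Let $\Pi$ be the projection onto the last $m_1$ coordinates. By (18),

$$\|\theta\|\le C\|\Pi\theta\|+Crt^{-1/2}\|\theta\|_{\Theta_1}\qquad\text{for }\theta\in\operatorname{span}\Theta_1. \tag{20}$$

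If $p=1$, take $\Theta=\Theta_1$. For $1<p<2$ we enlarge $\Theta_1$ by complex interpolation. On the complexification of $\operatorname{span}\Theta_1$, let $X_0$ have as its unit ball the complex absolutely convex hull of $\Theta_1$. Let $X_1$ have the norm $\|\cdot\|/(2r)$. Put $\vartheta=2-2/p$, and let $\Theta$ be the set of real vectors in the unit ball of $X_\vartheta=[X_0,X_1]_\vartheta$.

We use two facts ([3], Theorems 4.1.2 and 5.1.2). First, an operator with endpoint norms $M_0$ and $M_1$ has interpolated norm at most $M_0^{1-\vartheta}M_1^\vartheta$. Second, $[L_1(X_0),L_2(X_1)]_\vartheta=L_p(X_\vartheta)$ isometrically. They have three consequences.

- By (a), $\|\cdot\|_{X_1}\le\|\cdot\|_{X_0}$, and the interpolated norm lies between the two. Hence $\Theta\supset\Theta_1$ and $r\le\rho\le2r$.
- The map $(x_i)\mapsto\sum\epsilon_ix_i$ is a contraction from $\ell_1(X_0)$ to $L_1(X_0)$ and from $\ell_2(X_1)$ to $L_2(X_1)$. Hence $\Theta$ has type $p$ with constant 1.
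- Consider the norm $|x|=\inf\{\|x'\|_{X_0}+t^{1/2}\|x''\|_{X_1}:x=x'+x''\}$. The identity map into this norm has endpoint norms at most $1$ and $t^{1/2}$. Hence $|\theta|\le t^{\vartheta/2}=t^{1-1/p}$ on $\Theta$.

Taking real parts in the last statement, we can write each $\theta\in\Theta$ as $\theta'+\theta''$, with

$$\|\theta'\|_{\Theta_1}\le t^{1-1/p},\qquad\|\theta''\|\le2rt^{1/2-1/p}.$$

These conclusions are immediate when $p=1$.

Applying (20) to $\theta'$ gives

$$\|\theta\|^2\le C\|\Pi\theta\|^2+Cr^2t^{1-2/p}\qquad\text{on }\Theta.$$

Since $t\ge k^{p/(4-p)}$, Lemma 4 yields

$$na_n\le C\big(m_1^{1/2}+kt^{1-2/p}\big)\le Ck^{2/(4-p)}.$$

Finally, $k/4\le n\rho^2\le k$, and (b) gives $R^*\ge k^2/(1024n^2)$. □

PROOF OF THEOREM 7. (i) By (12), for $\delta\le1$ we have $a_\nu<\delta^2$ at $\nu=C\delta^{-(4\alpha+1)/(2\alpha)}$. Hence $d(\delta)\le C\delta^{-1/\alpha}$. The upper bounds in the proof of Theorem 3 now apply with $p=1$.

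(ii) Choose $\eta>0$ with $\alpha(2+10\eta)<1$. Set $w_j=c2^{-\eta j}$ for $j\ge1$, with $c$ chosen so that $\sum w_j^2\le c_0$. For each $k\in\{8,16,32,\ldots\}$, apply Lemma 3 with $m_j=2^j(k+j)$. This gives matrices $G_{kj}$ and a map $A_k$. Place the ranges of the $A_k$ in disjoint sets of coordinates, put $r_k=k^{-\alpha}$, and define

$$\Theta=\Big\{\sum_kr_kA_kx^{(k)}:\ \sum_k\|x^{(k)}\|_1\le1\Big\}.$$

This set is symmetric and convex. It is compact because each $A_k$ has finite rank, (a) holds and $r_k\to0$.

The smallest admissible $k$ with $nr_k^2\le k/4$ is of order $n^{1/(2\alpha+1)}$. So (b) gives $R^*\ge cn^{-4\alpha/(2\alpha+1)}$. In view of (i), it remains only to prove (12).

Fix $0<\delta<r_8$. For each $k$ with $r_k>\delta$, let $j_k$ be the least positive integer with $2^{j_k}\ge(r_k/\delta)^2$. By (18), both $\|x\|$ and $\|G_{kj}x\|$ for $j>j_k$ are at most

$$\|G_{kj_k}x\|+2C_0(\delta/r_k)\|x\|_1 .$$

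Therefore

$$r_k^2\|A_kx\|^2\le Cr_k^2\sum_{j\le j_k}\|G_{kj}x\|^2+C\delta^2\|x\|_1^2 .$$

If $r_k\le\delta$, the left-hand side is at most $4\delta^2\|x\|_1^2$.

Let $H$ be the diagonal matrix that equals $w_j^{-2}$ on the coordinates belonging to $G_{kj}$, for $r_k>\delta$ and $j\le j_k$, and equals zero elsewhere. Summing over $k$ gives

$$\|\theta\|^2\le C\langle H\theta,\theta\rangle+C\delta^2\qquad\text{on }\Theta.$$

Since $k+j\le Ck2^{\eta j}$,

$$\|H\|_F^2\le C\sum_{k<\delta^{-1/\alpha}}k\,2^{(1+5\eta)j_k}\le C\delta^{-(2+10\eta)}\sum_{k<\delta^{-1/\alpha}}k^{1-\alpha(2+10\eta)}\le C\delta^{-1/\alpha}.$$

The last step uses the facts that $k$ runs over powers of two and that its exponent is positive. Lemma 4 now gives $a_n\le C(\delta^2+\delta^{-1/(2\alpha)}/n)$. Taking $\delta=n^{-2\alpha/(4\alpha+1)}$ proves (12). □
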